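\documentclass{amsart}
\usepackage{amssymb,mathrsfs,enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\N}{\mathbb{N}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\BB}{\mathscr{B}}
\newcommand{\val}[1]{\langle #1\rangle}

\begin{document}

\title[An injective space not isomorphic to a $1$-injective space]{An injective Banach space which is not isomorphic to any $1$-injective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{46B26, 46M10, 46E15 (primary); 03E05, 06E10, 47L10, 54G05}
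\keywords{Injective Banach space, $\mathcal P_\lambda$-space, extremally disconnected space, few operators, complete Boolean algebra, almost disjoint family.}

\begin{abstract}
We construct, in \textsf{ZFC}, a compact Hausdorff space $\Omega$ such that $C(\Omega)$ is $2$-injective but is not isomorphic to any $1$-injective Banach space. This gives a negative answer to the classical question whether every $\mathcal P_\lambda$-space is isomorphic to a $\mathcal P_1$-space. The constant $2$ is optimal among spaces of continuous functions, and the density of the example, the continuum, is the least possible.

The example comes from an extremally disconnected compact space with few operators. We also obtain a $1$-injective Banach space which contains no copy of its square and whose algebra of operators has characters.

The underlying complete Boolean algebra is built by iterating algebras of bounded slaloms along an almost disjoint family. The iteration is interleaved with a maximality argument from the theory of irresolvable spaces.
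\end{abstract}

\maketitle

\section{Introduction}
\noindent
An \emph{operator} is a bounded linear map between Banach spaces over the field~$\K$ of real or complex numbers. A compact Hausdorff space is \emph{extremally disconnected} if each of its open subsets has open closure. We study the Banach spaces which can take the place of the scalars in the Hahn--Banach theorem.

\begin{definition}
Let $\lambda\geq1$. A Banach space $X$ is \emph{$\lambda$-injective}, or a \emph{$\mathcal P_\lambda$-space}, if every operator $T$ from a subspace of a Banach space $Y$ into $X$ has an extension to $Y$ of norm at most $\lambda\|T\|$. It is \emph{injective} if it is $\lambda$-injective for some~$\lambda$.
\end{definition}

By the theorem of Nachbin, Goodner and Kelley \cite{nachbin,goodner,kelley}, extended to complex scalars by Hasumi~\cite{hasumi}, a Banach space is $1$-injective if and only if it is isometric to $C(L)$ for an extremally disconnected compact space~$L$. The range of a projection of norm at most $\lambda$ on such a space is $\lambda$-injective. It is a long-standing problem whether every injective Banach space is isomorphic to a $1$-injective one; see \cite{zippin} and~\cite{accgm} for accounts.

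The answer is positive for subspaces of $\ell_\infty$ (Lindenstrauss~\cite{lindenstrauss}) and for biduals (Haydon~\cite{haydon}). Amir~\cite{amir1} and Isbell and Semadeni~\cite{is} proved that if $C(\Omega)$ is $\lambda$-injective for some $\lambda<2$, then it is $1$-injective, and Wolfe~\cite{wolfe} analysed the case $\lambda<3$. In the negative direction, Plebanek and Salguero-Alarc\'on~\cite{ps} used almost disjoint families to find a complemented subspace of a $C(K)$-space which is not isomorphic to a $C(K)$-space. Their $K$ is scattered, so that subspace is not injective. We show that the answer to the problem is negative.

\begin{theorem}\label{main}
There is a compact Hausdorff space $\Omega$ such that $C(\Omega)$ is $2$-injective and is not isomorphic to any $1$-injective Banach space. The space $\Omega$ has weight $\cc$ and satisfies the countable chain condition.
\end{theorem}

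No additional set-theoretic axioms are used. The constant $2$ cannot be lowered, by the result of \cite{amir1,is} just quoted. Neither can the weight, since every infinite-dimensional injective space contains $\ell_\infty$ by a theorem of Rosenthal~\cite{rosenthal}.

Our starting point is a question of Koszmider and Laustsen \cite[Section~6.3]{kl}: how few operators can a $C(K)$-space have? They measure this by the characters on the algebra $\BB(C(K))$ of all operators, and they construct a scattered space for which every operator is a scalar plus an operator with separable range. The earlier spaces with few operators of Koszmider~\cite{few} and Plebanek~\cite{plebanek} are not injective either. In these constructions an unwanted operator is excluded by arranging that it does not extend to the final space. That method is unavailable for injective spaces, but a form of the conclusion survives. Write $M_g$ for multiplication by~$g$.

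\begin{theorem}\label{few}
There are an infinite, extremally disconnected compact space $F$ and a contractive algebra homomorphism $\sigma\colon\BB(C(F))\to C(F)$ such that $\sigma(M_g)=g$ for every $g\in C(F)$. Moreover, $C(F)^{k+1}$ does not embed isomorphically in $C(F)^k$ for any $k\geq1$.
\end{theorem}

The construction has the following consequences, which are discussed in Section~\ref{final}.
\begin{enumerate}[label={\normalfont(\roman*)}]
\item An infinite-dimensional $1$-injective space need not be isomorphic to its square, and its algebra of operators may have characters. We know of no earlier example of an infinite-dimensional injective space which is not isomorphic to its square.
\item A subspace of a $1$-injective space which has a $1$-injective complement need not be isomorphic to a $1$-injective space.
\item An injective space may contain the $c_0$-sum of a sequence of $1$-injective spaces without containing their $\ell_\infty$-sum.
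\end{enumerate}

Several ingredients have predecessors. Gluing extremally disconnected spaces along closed sets is the classical way to produce injective spaces of continuous functions \cite{amir2,is,wolfe}. Our building block is a bounded version of localization forcing (see~\cite{bj}), although no knowledge of forcing is needed. Rapidly growing parameters were used to make generic objects unique by Judah and Shelah~\cite{js} and by Horowitz and Shelah~\cite{hs}, and complete Boolean algebras with few embeddings were constructed by Shelah~\cite{shelah}. The maximality argument in Lemma~\ref{maximal} is a Boolean version of one due to Hewitt~\cite{hewitt} and van Douwen~\cite{vd}. A different connection between almost disjoint families and injectivity appears in~\cite{ls}. The new point is to combine rigidity with irresolvability so that a nowhere dense retract occurs exactly once, and to see that a $1$-injective space cannot omit it.

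\subsection*{Organization.}
Section~\ref{outline} introduces rigid pairs of Boolean algebras and derives Theorem~\ref{main} from an existence statement and four lemmas. The lemmas are proved in Section~\ref{operators}. Sections~\ref{slaloms} and~\ref{construction} construct a rigid pair and do not depend on Section~\ref{operators}. Section~\ref{final} contains the proof of Theorem~\ref{few}, the remaining consequences and some questions.

\subsection*{Notation and terminology.}
We write $\N=\{0,1,2,\ldots\}$, and $\cc$ is the cardinality of the continuum. Finite direct sums carry the maximum norm.

Our reference for Boolean algebras is~\cite{koppelberg}. The set of nonzero elements of a Boolean algebra $\fB$ is $\fB^+$. A subset of $\fB^+$ is \emph{dense} if every element of $\fB^+$ lies above one of its members, and $\fB$ is \emph{ccc} if every family of pairwise disjoint nonzero elements is countable. We identify elements of $\fB$ with clopen subsets of its Stone space, which is extremally disconnected when $\fB$ is complete. We use Sikorski's theorem that a homomorphism from a subalgebra of a Boolean algebra into a complete Boolean algebra extends to the whole algebra.

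In an extremally disconnected compact space, disjoint open sets have disjoint closures, and every bounded continuous function on a dense open set has a unique continuous extension. Retracts of such spaces are extremally disconnected.

Finally, let $R$ be an operator from a subspace of $C(K)$ into $C(L)$. Choosing suitable unimodular coefficients at each point of $L$ shows that
\begin{equation}\label{signs}
\Bigl\|\sum_{t\in I}|Rf_t|\Bigr\|\leq\|R\|\,\Bigl\|\sum_{t\in I}|f_t|\Bigr\|
\end{equation}
for every finite family $(f_t)_{t\in I}$ in its domain.

\section{Outline of the proof of Theorem~\ref{main}}\label{outline}

\subsection{A retract which occurs only once}
This subsection serves only as motivation. Let $K$ be extremally disconnected, and let $F$ be a nowhere dense retract of~$K$. Then $C(K)$ is the direct sum of a copy of $C(F)$ and the space $X$ of functions vanishing on~$F$. In familiar cases, such as $K=\beta\N$, the space $X$ contains infinitely many further copies of $C(F)$, and $X$ is isomorphic to~$C(K)$. We shall arrange that $X$ contains no copy of~$C(F)$.

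At the same time, $K$ will be the closure of a sequence of disjoint clopen sets $e_n$ which miss $F$, so $X$ will contain every $C(e_n)$. Suppose that $X$ were isomorphic to $C(L)$ with $L$ extremally disconnected. Rigidity would force essential parts of the spaces $C(e_n)$ to have disjoint supports in~$L$. In $C(L)$, bounded disjoint sequences can be summed, and summing these parts would restore a part of the missing copy of~$C(F)$.

\subsection{Rigid pairs}
Let $\fB$ be a complete Boolean algebra which contains $\mathcal P(\N)$ as a complete subalgebra, and let $K$ be its Stone space. Write $e_n$ for the element $\{n\}$ of~$\fB$. The sets $e_n$ are pairwise disjoint, and their union is dense in~$K$. A subset of $\N$ is \emph{periodic} if it is a union of residue classes modulo some positive integer. The periodic sets form an algebra which separates the points of $\N$ and whose nonempty members are infinite.

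\begin{definition}
A subalgebra $\fA$ of $\fB$ is \emph{diffuse} if it contains the periodic sets and every element of $\fA^+$ meets infinitely many of the~$e_n$. We write $E$ for the closed linear span of $\{1_p:p\in\fA\}$ in $C(K)$.
\end{definition}

\begin{definition}\label{rigid}
We call $(\fA,\fB)$ a \emph{rigid pair} if $\fB$ is ccc, $\fA$ is diffuse, and the following two conditions hold.
\begin{enumerate}
\item \emph{(Irresolvability)} For all $a\in\fB$ and $p\in\fA^+$ there is $p'\in\fA^+$ with $p'\leq p$ such that $p'\leq a$ or $p'\wedge a=0$.
\item \emph{(Separation)} Let $L$ be a compact Hausdorff space and $p_0\in\fA^+$. For $i\in\N$, let $u_i\in\fA$, and let $R_i\colon E\to C(L)$ and $S_i\colon C(L)\to C(K)$ be operators. Then there is $P\in\fA^+$ with $P\leq p_0$ such that $S_ig$ vanishes outside $u_i$ whenever
\[ i\in\N,\qquad p\in\fA,\qquad p\leq P\wedge u_i,\qquad g\in C(L),\qquad |g|\leq|R_i1_p|. \]
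\end{enumerate}
\end{definition}

\begin{proposition}[Existence]\label{existence}
There is a rigid pair $(\fA,\fB)$ with $|\fB|=\cc$.
\end{proposition}

For the next four lemmas, fix a rigid pair. Set
\[ \fN=\{a\in\fB:\text{no element of $\fA^+$ lies below $a$}\},\qquad F=K\setminus\bigcup\fN, \]
\[ X=\{f\in C(K):f|F=0\},\qquad X_{k,l}=C(K)^k\oplus X^l\quad(k,l\in\N). \]

\begin{lemma}[Retraction]\label{retraction}
There is a continuous retraction $\rho\colon K\to F$. The set $F$ misses every $e_n$ and meets every $p\in\fA^+$. Every nonempty open subset of $F$ contains $p\cap F$ for some $p\in\fA^+$.
\end{lemma}

\begin{lemma}[Local scalars]\label{scalars}
Let $T\colon E\to C(K)$ be an operator, $\varepsilon>0$ and $p_0\in\fA^+$. Then there are $\lambda\in\K$ and $P\in\fA^+$ with $P\leq p_0$ such that
\[ \|T1_p-\lambda1_p\|\leq\varepsilon\qquad(p\in\fA,\ p\leq P). \]
\end{lemma}

An operator $T$ defined on $E^N$ is \emph{somewhere bounded below} if there are $P\in\fA^+$ and $\delta>0$ such that
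\[ \|T(x_11_p,\ldots,x_N1_p)\|\geq\delta\max_t|x_t|\qquad(x\in\K^N,\ p\in\fA^+,\ p\leq P). \]
Every isomorphic embedding has this property.

\begin{lemma}[Counting]\label{counting}
If an operator $T\colon E^N\to X_{k,l}$ is somewhere bounded below, then $N\leq k$.
\end{lemma}

\begin{lemma}[Summation]\label{summation}
Suppose that $N=k+l\geq1$ and that $X_{k,l}$ is isomorphic to a $1$-injective space. Then some operator $T\colon E^N\to X_{k,l}$ is somewhere bounded below.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{main}]
Take the rigid pair from Proposition~\ref{existence}. By Lemmas~\ref{counting} and~\ref{summation},
\begin{equation}\label{iff}
X_{k,l}\text{ is isomorphic to a $1$-injective space only if }l=0.
\end{equation}
Form $\Omega$ from two disjoint copies of $K$ by identifying each point of $F$ with its copy. Then $\Omega$ is a ccc compact Hausdorff space, and $C(\Omega)$ is isometric to
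\[ W=\{(f,g)\in C(K)^2:f|F=g|F\}. \]
For $(f,g)\in C(K)^2$, let $h=\frac12(f-g)\circ\rho$. The map $(f,g)\mapsto(f-h,g+h)$ is a projection of norm at most $2$ from the $1$-injective space $C(K)^2$ onto~$W$. Hence $C(\Omega)$ is $2$-injective.

The map $(f,g)\mapsto(f,g-f)$ is an isomorphism of $W$ onto $X_{1,1}$. By~\eqref{iff}, $C(\Omega)$ is not isomorphic to a $1$-injective space. Finally, $C(K)$ has density $\cc$, hence so does $W$, and $\Omega$ has weight~$\cc$.
\end{proof}

\section{Operators associated with a rigid pair}\label{operators}
\noindent
We keep the notation of Section~\ref{outline}.

\begin{proof}[Proof of Lemma~\ref{retraction}]
The set $\fN$ is downward closed and disjoint from $\fA^+$. Suppose that $a,b\in\fN$ and that $p\leq a\vee b$ for some $p\in\fA^+$. Irresolvability gives $p'\in\fA^+$ below $p$ which lies below $a$ or is disjoint from~$a$. In the second case $p'\leq b$, so both cases are impossible. Thus $\fN$ is a proper ideal, and $F$ is the Stone space of $\fB/\fN$.

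The quotient map $\pi\colon\fB\to\fB/\fN$ is injective on $\fA$, and $\pi[\fA^+]$ is dense in $\fB/\fN$ by the definition of~$\fN$. Also $e_n\in\fN$ because $\fA$ is diffuse. This proves all the assertions except the first.

By Sikorski's theorem, there is a homomorphism $h\colon\fB/\fN\to\fB$ such that $h\pi(p)=p$ for $p\in\fA$. Let $c\in\fB/\fN$. The element $\pi h(c)$ lies above every member of $\pi[\fA]$ below $c$, and is disjoint from every member of $\pi[\fA]$ disjoint from~$c$. Density gives $\pi h(c)=c$. The continuous map $\rho\colon K\to F$ dual to $h$ is therefore a retraction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{scalars}]
Call $(q,v)\in\fB^+\times\fA$ \emph{good} if $q\leq v$ and
\[ |T1_p|\leq\varepsilon/2\ \text{ on }q\setminus p\qquad(p\in\fA,\ p\leq v). \]
We claim that every $b_0\in\fB^+$ lies above the first entry of a good pair. Suppose not, and put $c_0=1$. Given $(b_k,c_k)\in\fB^+\times\fA$ with $b_k\leq b_0\wedge c_k$, this pair is not good. So there are $a_k\in\fA$ below $c_k$ and $b_{k+1}\in\fB^+$ below $b_k\setminus a_k$ such that $|T1_{a_k}|>\varepsilon/2$ on $b_{k+1}$. Put $c_{k+1}=c_k\setminus a_k$ and continue. The sets $a_k$ are pairwise disjoint, and $\sum_{k<m}|T1_{a_k}|>m\varepsilon/2$ on $b_m$ for $m\geq1$. For large $m$ this contradicts~\eqref{signs}, and the claim follows.

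Since $\fB$ is ccc, there is a countable family of good pairs $(q_i,v_i)$ such that the $q_i$ are pairwise disjoint and have dense union in~$K$. Let $\varphi\in C(K)$ be the function which equals $T1_{v_i}$ on $q_i$ for each~$i$. Apply Separation with $L=K$, $u_i=1\setminus v_i$, $R_i=T$ and $S_i$ the identity. We obtain $P_0\in\fA^+$ below $p_0$ such that $T1_{p\setminus v_i}$ vanishes on $v_i$ for all $i$ and all $p\in\fA$ below~$P_0$.

Fix such a $p$. On $q_i$ we have $T1_p=T1_{p\wedge v_i}$. Since $(q_i,v_i)$ is good,
\[ |T1_p|\leq\varepsilon/2\ \text{ on }q_i\setminus p,\qquad |T1_p-\varphi|=|T1_{v_i\setminus p}|\leq\varepsilon/2\ \text{ on }q_i\wedge p. \]
By continuity, $\|T1_p-\varphi1_p\|\leq\varepsilon/2$.

Partition $K$ into finitely many clopen sets on each of which $\varphi$ is within $\varepsilon/2$ of a constant. Repeated use of Irresolvability gives $P\in\fA^+$ below $P_0$ which is contained in one of these sets. Let $\lambda$ be the corresponding constant.
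\end{proof}

\begin{proof}[Proof of Lemma~\ref{counting}]
Let $P$ and $\delta$ witness that $T$ is somewhere bounded below, and suppose that $N>k$. Write $T$ as a matrix of operators $T_{st}\colon E\to C(K)$, where $1\leq s\leq k+l$ and $1\leq t\leq N$. Fix $\varepsilon>0$ with $2N\varepsilon<\delta$. Applying Lemma~\ref{scalars} to the entries in turn, we find scalars $\lambda_{st}$ and $p\in\fA^+$ below $P$ such that
\[ \|T_{st}1_p-\lambda_{st}1_p\|\leq\varepsilon\quad\text{for all $s$ and $t$}. \]
If $s>k$, then $T_{st}1_p$ vanishes on the nonempty set $p\cap F$, so $|\lambda_{st}|\leq\varepsilon$. Since $N>k$, there is $x\in\K^N$ with $\max_t|x_t|=1$ and $\sum_t\lambda_{st}x_t=0$ for all $s\leq k$. Then every coordinate of $T(x_11_p,\ldots,x_N1_p)$ has norm at most $2N\varepsilon<\delta$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{summation}]
Let $U\colon X_{k,l}\to C(L)$ be a surjective isomorphism, where $L$ is extremally disconnected. Let $V_1,\ldots,V_N\colon C(L)\to C(K)$ be the coordinates of $U^{-1}$. Since $e_n$ misses $F$, we have $1_{e_n}f\in X$ for every $f\in C(K)$. So we may define operators $R_{n,t}\colon E\to C(L)$ by
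\[ R_{n,t}f=U(0,\ldots,0,1_{e_n}f,0,\ldots,0), \]
with $1_{e_n}f$ in position~$t$. Apply Separation to the countably many triples $(J,R_{n,t},V_s)$ with $J$ periodic, and let $P\in\fA^+$ be the resulting element.

Suppose that $p\in\fA$, $p\leq P$ and $|g|\leq|R_{n,t}1_p|$. Given $r\neq n$, choose a periodic set $J$ with $n\in J$ and $r\notin J$. Then $R_{n,t}1_p=R_{n,t}1_{p\wedge J}$, so each $V_sg$ vanishes outside $J$, and in particular on~$e_r$. Hence each $V_sg$ vanishes outside~$e_n$.

Now take $n\neq n'$ and $p,p'\in\fA$ below $P$, and let
\[ g=\min\bigl(|R_{n,t}1_p|,|R_{n',t'}1_{p'}|\bigr). \]
Each $V_sg$ vanishes outside $e_n$ and outside $e_{n'}$. Thus $U^{-1}g=0$, and so $g=0$. It follows that the open sets
\[ O_n=\{y\in L:(R_{n,t}1_p)(y)\neq0\text{ for some $t$ and some $p\in\fA$ below }P\} \]
are pairwise disjoint. Their closures $L_n$ are pairwise disjoint clopen sets.

For $f=(f_1,\ldots,f_N)\in E^N$, put
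\[ U_nf=U(1_{e_n\wedge P}f_1,\ldots,1_{e_n\wedge P}f_N)=\sum_tR_{n,t}(1_Pf_t). \]
Each $1_Pf_t$ belongs to the closed span of $\{1_p:p\in\fA,\ p\leq P\}$, so $U_nf$ vanishes outside~$L_n$. Because $L$ is extremally disconnected, there is a unique $\Phi f\in C(L)$ which equals $U_nf$ on $L_n$ for every $n$ and vanishes outside the closure of $\bigcup_nL_n$. The map $\Phi$ is linear, and $\|\Phi f\|=\sup_n\|U_nf\|$. Therefore
\[ \|U^{-1}\|^{-1}\max_t\|1_Pf_t\|\leq\|\Phi f\|\leq\|U\|\,\|f\|. \]
The operator $T=U^{-1}\Phi$ is somewhere bounded below, as witnessed by~$P$.
\end{proof}

\section{Complete Boolean algebras built from slaloms}\label{slaloms}

\subsection{The parameters}
Put $w_j=((j+1)!)^3$ for $j\in\N$. We use only that
\begin{equation}\label{widths}
w_j\geq\max(1,2j),\qquad\text{and}\qquad w_{j'}\geq j^2w_j\quad\text{for }j'>j.
\end{equation}
We define nonempty finite sets $Z_j$ and $H_j$ by recursion. Suppose that they have been defined for all indices below~$j$. A \emph{stem} of length $|s|=\ell\leq j$ is an element $s$ of $\prod_{i<\ell}H_i$. A \emph{$j$-pattern} is a pair consisting of a stem of length at most $j$ and a subset of $\prod_{i<j}Z_i$. Let $r_j$ be the number of $j$-patterns. Choose $Z_j$ with
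\begin{equation}\label{sizes}
|Z_j|=(j+1)\,w_j\,r_j^{\,j},
\end{equation}
and let $H_j$ be the set of subsets of $Z_j$ with at most $w_j$ elements.

Set $Z=\prod_jZ_j$, a compact metrizable space, and $Y=\prod_jH_j$. Elements of $Y$ are called \emph{slaloms}. For $\Gamma\subseteq Z$, write
\[ \Gamma(j)=\{z(j):z\in\Gamma\},\qquad\Gamma|j=\{(z(0),\ldots,z(j-1)):z\in\Gamma\}. \]

\subsection{One step}
Let $\fC$ be a Boolean algebra with Stone space $K_\fC$, and let $v=(v_j)_{j\in\N}$ be a sequence in~$\fC$. For a stem $s$ and a finite set $\Gamma\subseteq Z$, define
\[ [s,\Gamma]=\bigl\{(x,y)\in K_\fC\times Y: y\text{ extends }s,\text{ and }\Gamma(j)\subseteq y(j)\text{ if }j\geq|s|\text{ and }x\in v_j\bigr\}. \]
Thus the slalom must capture $\Gamma$ at the coordinate $j$, but only over the set~$v_j$. Note that $[s,\Gamma]\cap[s,\Gamma']=[s,\Gamma\cup\Gamma']$.

Let $\fC[v]$ be the algebra of subsets of $K_\fC\times Y$ generated by the sets $[s,\Gamma]$ and the sets $c\times Y$ for $c\in\fC$. We identify $c$ with $c\times Y$, so $\fC$ is a subalgebra of $\fC[v]$.

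\begin{lemma}\label{step}
\begin{enumerate}
\item Let $c\in\fC^+$. Suppose that for each $j\geq|s|$, either $|\Gamma(j)|\leq w_j$ or $c\wedge v_j=0$. Then $c\wedge[s,\Gamma]\neq0$. This applies in particular if $|\Gamma|\leq\max(1,2|s|)$.
\item Let $\fD$ be a subalgebra of $\fC$ containing every $v_j$. Each nonzero element of the algebra generated by $\fD$ and the sets $[s,\Gamma]$ lies above an element $c\wedge[s,\Gamma]$ with $c\in\fD^+$ and $|\Gamma|\leq|s|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take $x\in c$. Extend $s$ to $y\in Y$ by putting $y(j)=\Gamma(j)$ if $|\Gamma(j)|\leq w_j$, and $y(j)=\emptyset$ otherwise. Then $(x,y)\in c\wedge[s,\Gamma]$. The last assertion follows from~\eqref{widths}.

(2) The given element is a Boolean combination of some $c_1,\ldots,c_m\in\fD$ and $[s_1,\Gamma_1],\ldots,[s_m,\Gamma_m]$. Let $(x,y)$ be one of its points. Choose $\ell\geq\sum_i(|s_i|+|\Gamma_i|)$ so large that whenever $(x,y)\notin[s_i,\Gamma_i]$, this is witnessed at a coordinate $j<\ell$.

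Let $s$ be the initial segment of $y$ of length $\ell$, and let $\Gamma$ be the union of those $\Gamma_i$ for which $(x,y)\in[s_i,\Gamma_i]$. Let $c$ be the atom containing $x$ in the finite algebra generated by $c_1,\ldots,c_m$ and $v_0,\ldots,v_{\ell-1}$. Every point of $c\wedge[s,\Gamma]$ belongs to the same sets $c_i$ and $[s_i,\Gamma_i]$ as $(x,y)$, and hence to the given element.
\end{proof}

\subsection{The iteration}
Fix an almost disjoint family $(A_\xi)_{\xi<\cc}$ of infinite subsets of $\N$, so $A_\xi\cap A_\eta$ is finite for $\xi\neq\eta$. We consider increasing chains $(\fB_\alpha)_{\alpha\leq\cc}$ of complete Boolean algebras of the following form.
\begin{itemize}
\item $\fB_0=\mathcal P(\N)$.
\item $\fB_{\xi+1}$ is the completion of $\fB_\xi[v_\xi]$, where $v_\xi=(v_{\xi,j})_{j\in\N}$ is a sequence in $\fB_\xi$ such that $v_{\xi,j}=0$ for $j\notin A_\xi$.
\item For a limit ordinal $\alpha$, $\fB_\alpha$ is the completion of $\bigcup_{\xi<\alpha}\fB_\xi$.
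\end{itemize}
The sequences $v_\xi$ will be chosen in Section~\ref{construction}. We write $[s,\Gamma]_\xi$ for the element $[s,\Gamma]$ of $\fB_{\xi+1}$.

A \emph{condition} is a tuple $d=(n,(s_\xi,\Gamma_\xi)_{\xi\in\Delta})$, where $n\in\N$, the \emph{support} $\Delta\subseteq\cc$ is finite, each $s_\xi$ is a stem, and $\Gamma_\xi\subseteq Z$ satisfies $|\Gamma_\xi|\leq|s_\xi|$. Its \emph{value} is
\[ \val{d}=e_n\wedge\bigwedge_{\xi\in\Delta}[s_\xi,\Gamma_\xi]_\xi. \]
The condition $d|\alpha$ is obtained by replacing $\Delta$ with $\Delta\cap\alpha$.

\begin{lemma}\label{iteration}
Let $\alpha\leq\gamma\leq\cc$.
\begin{enumerate}
\item If $d$ is a condition with support in $\gamma$ and $c\in\fB_\alpha$ is disjoint from $\val{d}$, then $c$ is disjoint from $\val{d|\alpha}$.
\item The values of conditions with support in $\gamma$ are nonzero and form a dense subset of~$\fB_\gamma$.
\item $\fB_\gamma$ is ccc and has cardinality $\cc$.
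\item $\fB_\alpha$ is a complete subalgebra of $\fB_\gamma$.
\end{enumerate}
Moreover, $\fB_\cc=\bigcup_{\xi<\cc}\fB_\xi$.
\end{lemma}

\begin{proof}
(1) Suppose that $c\wedge\val{d|\alpha}\neq0$. Intersect this element with $[s_\xi,\Gamma_\xi]_\xi$ for $\xi\in\Delta\setminus\alpha$ in increasing order. Before the step $\xi$, the element obtained so far belongs to $\fB_\xi$, so Lemma~\ref{step}(1) shows that it remains nonzero. Hence $c\wedge\val{d}\neq0$.

(2) Values are nonzero by (1) with $\alpha=0$ and $c=1$. Density follows by induction on $\gamma$, using Lemma~\ref{step}(2) at successor steps.

(3) By the $\Delta$-system lemma, any uncountable family of conditions has two members with the same $n$ and with the same stems on the intersection of their supports. The meet of their values has the form $e_n\wedge\bigwedge_\xi[s_\xi,\Gamma_\xi]_\xi$ with $|\Gamma_\xi|\leq2|s_\xi|$. It is nonzero by repeated use of Lemma~\ref{step}(1). So $\fB_\gamma$ is ccc. Each of its elements is the supremum of countably many values, and there are at most $\cc$ conditions. As $\fB_\gamma\supseteq\mathcal P(\N)$, its cardinality is~$\cc$.

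(4) Let $b$ be the supremum of $\mathcal S\subseteq\fB_\alpha$ in $\fB_\alpha$. If $b$ is not its supremum in $\fB_\gamma$, then some value $\val{d}\in\fB_\gamma$ lies below $b$ and is disjoint from every member of~$\mathcal S$. By (1), the same is true of $\val{d|\alpha}\in\fB_\alpha^+$, which is impossible.

Finally, every element of $\fB_\cc$ is the supremum of countably many values. These lie in a single $\fB_\xi$ with $\xi<\cc$, because $\cc$ has uncountable cofinality. Now apply~(4).
\end{proof}

Statements (1)--(4) depend only on the sequences $v_\xi$ for $\xi<\gamma$, so they may be used while the chain is being constructed.

Fix $\beta<\cc$ and an integer $k\geq1$. A condition $(n,(s_\xi,\Gamma_\xi)_{\xi\in\Delta})$ is \emph{$(\beta,k)$-bounded} if $|\Delta|\leq k$, all its stems have length at most $k$, and
\[ A_\xi\cap A_\beta\subseteq\{0,\ldots,k-1\}\qquad(\xi\in\Delta\setminus\{\beta\}). \]
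By almost disjointness, every condition is $(\beta,k)$-bounded for all large~$k$.

\begin{lemma}[Compatibility]\label{compatibility}
Let $j\in A_\beta$ with $j\geq k$. For $t\in Z_j$, let $d_t$ be $(\beta,k)$-bounded conditions, all with the same first entry $n$, such that $\val{d_t}\wedge v_{\beta,j}=0$. Then there is $I\subseteq Z_j$ with $|I|=jw_j$ and $\bigwedge_{t\in I}\val{d_t}\neq0$.
\end{lemma}

\begin{proof}
Write $d_t=(n,(s^t_\xi,\Gamma^t_\xi)_{\xi\in\Delta_t})$. The map $\pi_t\colon\xi\mapsto(s^t_\xi,\Gamma^t_\xi|j)$ assigns a $j$-pattern to each element of~$\Delta_t$. A uniformly random map from the finite set $\bigcup_t\Delta_t$ to the set of $j$-patterns extends $\pi_t$ with probability at least $r_j^{-j}$. By~\eqref{sizes}, some such map extends $\pi_t$ for all $t$ in a set $I$ of size~$jw_j$.

Let $\Delta=\bigcup_{t\in I}\Delta_t$. For $\xi\in\Delta$, consider those $t\in I$ with $\xi\in\Delta_t$. Let $s_\xi$ be their common stem $s^t_\xi$, and let $\Gamma_\xi$ be the union of their sets $\Gamma^t_\xi$. Then
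\[ \bigwedge_{t\in I}\val{d_t}=e_n\wedge\bigwedge_{\xi\in\Delta}[s_\xi,\Gamma_\xi]_\xi. \]
We form this meet in increasing order of~$\xi$. Let $\xi\in\Delta$, and suppose that
\[ c=e_n\wedge\bigwedge_{\eta\in\Delta\cap\xi}[s_\eta,\Gamma_\eta]_\eta\in\fB_\xi \]
is nonzero. We check the hypothesis of Lemma~\ref{step}(1) at each coordinate $j'\geq|s_\xi|$.
\begin{itemize}
\item If $j'<j$, then the sets $\Gamma^t_\xi(j')$ coincide because the patterns do. Hence $|\Gamma_\xi(j')|\leq|s_\xi|\leq j'\leq w_{j'}$.
\item If $j'>j$, then $|\Gamma_\xi(j')|\leq k|I|\leq j^2w_j\leq w_{j'}$ by~\eqref{widths}.
\item If $j'=j$ and $\xi\neq\beta$, then $j\notin A_\xi$ by boundedness, so $v_{\xi,j}=0$.
\item If $j'=j$ and $\xi=\beta$, take any $t\in I$. Then $c\leq\val{d_t|\beta}$, which is disjoint from $v_{\beta,j}$ by Lemma~\ref{iteration}(1).
\end{itemize}
Thus $c\wedge[s_\xi,\Gamma_\xi]_\xi\neq0$, and the lemma follows by induction.
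\end{proof}

\section{Construction of a rigid pair}\label{construction}
\noindent
In this section we prove Proposition~\ref{existence}. Irresolvability will come from the following observation.

\begin{lemma}\label{maximal}
Let $\fB$ be a complete Boolean algebra containing $\mathcal P(\N)$ as a complete subalgebra. Every diffuse subalgebra of $\fB$ is contained in a maximal one, and every maximal diffuse subalgebra $\fA$ satisfies Irresolvability in~$\fB$.
\end{lemma}

\begin{proof}
The first assertion follows from Zorn's lemma. Suppose that $a\in\fB$ and $p\in\fA^+$ violate Irresolvability. Then every $b\in\fA^+$ below $p$ meets both $a$ and its complement.

For such a $b$, we claim that $b\wedge a$ meets infinitely many~$e_n$. Suppose that it meets $e_n$ only for $n$ in a finite set~$G$. Choose $m\notin G$ with $b\wedge e_m\neq0$, and a periodic set $J$ which contains $m$ and misses~$G$. Then $b\wedge J\in\fA^+$ lies below $p$ and is disjoint from $a$, a contradiction. In the same way, $b\setminus a$ meets infinitely many~$e_n$.

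Every element of the algebra generated by $\fA$ and $p\wedge a$ has the form
\[ (b_1\setminus p)\vee(b_2\wedge p\wedge a)\vee((b_3\wedge p)\setminus a)\qquad(b_1,b_2,b_3\in\fA). \]
So this algebra is diffuse, and maximality gives $p\wedge a\in\fA$. This is a nonzero element below both $p$ and $a$, contrary to our assumption.
\end{proof}

\subsection{The recursion}
Partition each $A_\xi$ into infinite sets $A_{\xi,i}$ for $i\in\N$. We construct a chain $(\fB_\alpha)_{\alpha\leq\cc}$ as in Section~\ref{slaloms}, together with an increasing chain of diffuse subalgebras $\fA_\alpha\subseteq\fB_\alpha$. Let $\fA_0$ be the algebra of periodic sets. At a limit ordinal $\alpha$, put $\fA_\alpha=\bigcup_{\xi<\alpha}\fA_\xi$.

At stage $\xi<\cc$, a bookkeeping rule, specified below, gives a sequence $(u_{\xi,i})_{i\in\N}$ in~$\fA_\xi$. Put
\[ v_{\xi,j}=u_{\xi,i}\quad(j\in A_{\xi,i}),\qquad v_{\xi,j}=0\quad(j\notin A_\xi). \]
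This determines $\fB_{\xi+1}$. For $z\in Z$, let $P_\xi(z)=[\emptyset,\{z\}]_\xi$, where $\emptyset$ is the empty stem.

The algebra generated by $\fA_\xi$ and all the elements $P_\xi(z)$ is diffuse. Indeed, by Lemma~\ref{step}(2), each of its nonzero elements lies above some $c\wedge[s,\Gamma]_\xi$ with $c\in\fA_\xi^+$ and $|\Gamma|\leq|s|$. By Lemma~\ref{step}(1), this element meets $e_n$ whenever $c$ does. Let $\fA_{\xi+1}$ be a maximal diffuse subalgebra of $\fB_{\xi+1}$ containing this algebra.

For the bookkeeping, fix a map $\xi\mapsto(\alpha(\xi),\gamma(\xi))$ from $\cc$ onto $\cc\times\cc$ all of whose fibres have cardinality~$\cc$. Once $\fA_\alpha$ is defined, enumerate the sequences in $\fA_\alpha$ in type $\cc$; this is possible by Lemma~\ref{iteration}(3). At stage $\xi$, use the sequence in $\fA_{\alpha(\xi)}$ with index $\gamma(\xi)$ if $\alpha(\xi)\leq\xi$, and the zero sequence otherwise.

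Put $\fA=\fA_\cc$ and $\fB=\fB_\cc$. Since $\cc$ has uncountable cofinality, every sequence in $\fA$ is used at unboundedly many stages. By Lemma~\ref{iteration}, $\fB$ is ccc, has cardinality $\cc$ and contains $\mathcal P(\N)$ as a complete subalgebra. The subalgebra $\fA$ is diffuse.

Given $a\in\fB$ and $p\in\fA^+$, there is $\xi<\cc$ with $a\in\fB_{\xi+1}$ and $p\in\fA_{\xi+1}$. Hence Lemma~\ref{maximal} gives Irresolvability.

\subsection{Verification of Separation}
Let $L$, $p_0$, $u_i$, $R_i$ and $S_i$ be as in Definition~\ref{rigid}(2). Choose $\beta<\cc$ such that $p_0\in\fA_\beta$ and $u_{\beta,i}=u_i$ for every~$i$. For each $z\in Z$, the element $P=p_0\wedge P_\beta(z)$ belongs to $\fA$ and is nonzero by Lemma~\ref{step}(1). We show that it has the required property for all $z$ outside a meagre set.

For $i,n\in\N$ and $k\geq1$, let $Z(i,n,k)$ be the set of $z\in Z$ for which there are $p\in\fA$, $g\in C(L)$ and a $(\beta,k)$-bounded condition $d$ with first entry $n$ such that
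\[ p\leq P_\beta(z)\wedge u_i,\qquad|g|\leq|R_i1_p|,\qquad\val{d}\wedge u_i=0,\qquad|S_ig|\geq1/k\ \text{ on }\val{d}. \]
If the required property fails for $z$, then $z$ belongs to one of these sets, because the values of conditions are dense in~$\fB$. By the Baire category theorem, it suffices to prove that each $Z(i,n,k)$ is nowhere dense.

Suppose that $Z(i,n,k)$ is dense in a basic open set obtained by fixing the first $\ell$ coordinates. Choose $j\in A_{\beta,i}$ such that
\begin{equation}\label{choice}
j\geq\max(k,\ell)\qquad\text{and}\qquad j>k\,\|R_i\|\,\|S_i\|.
\end{equation}
For each $t\in Z_j$, take $z_t\in Z(i,n,k)$ with $z_t(j)=t$, and let $p_t$, $g_t$ and $d_t$ be witnesses for~$z_t$. Since $v_{\beta,j}=u_i$, Lemma~\ref{compatibility} gives $I\subseteq Z_j$ with $|I|=jw_j$ such that the sets $\val{d_t}$ for $t\in I$ have a common point. Evaluating at that point, we obtain
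\begin{equation}\label{lower}
\Bigl\|\sum_{t\in I}|S_ig_t|\Bigr\|\geq\frac{jw_j}{k}.
\end{equation}

On the other hand, $p_t\leq P_\beta(z_t)\wedge v_{\beta,j}$, so $p_t$ lies below the element
\[ b_t=\{(x,y):t\in y(j)\}\in\fB_\beta[v_\beta]. \]
As $|y(j)|\leq w_j$ for every slalom $y$, any $w_j+1$ of the elements $b_t$ with distinct indices have zero meet. Hence $\|\sum_{t\in I}1_{p_t}\|\leq w_j$. Two applications of~\eqref{signs} give
\[ \Bigl\|\sum_{t\in I}|S_ig_t|\Bigr\|\leq\|S_i\|\,\Bigl\|\sum_{t\in I}|g_t|\Bigr\|\leq\|S_i\|\,\Bigl\|\sum_{t\in I}|R_i1_{p_t}|\Bigr\|\leq\|S_i\|\,\|R_i\|\,w_j. \]
This contradicts \eqref{choice} and~\eqref{lower}. Thus Separation holds, and the proof of Proposition~\ref{existence} is complete.\qed

\section{Consequences, context and open questions}\label{final}
\noindent
Throughout this section, $K$, $F$, $X$ and $\rho$ are those associated with the rigid pair constructed above.

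\subsection{A $1$-injective space with few operators}
\begin{proof}[Proof of Theorem~\ref{few}]
By Lemma~\ref{retraction}, $F$ is extremally disconnected. The restriction map $E\to C(F)$ is isometric because $F$ meets every member of $\fA^+$; in particular, $F$ is infinite. The map $f\mapsto f\circ\rho$ embeds $C(F)$ isometrically in~$C(K)$. An embedding of $C(F)^{k+1}$ in $C(F)^k$ would therefore give an embedding of $E^{k+1}$ in $X_{k,0}$, contrary to Lemma~\ref{counting}.

Let $T\in\BB(C(F))$. Call $(P,\lambda)\in\fA^+\times\K$ an \emph{$\varepsilon$-approximation} of $T$ if
\[ \|T1_{p\cap F}-\lambda1_{p\cap F}\|\leq\varepsilon\qquad(p\in\fA,\ p\leq P). \]
Apply Lemma~\ref{scalars} to the operator $f\mapsto(T(f|F))\circ\rho$ and restrict to~$F$. This shows that, for each $\varepsilon>0$, the first entries of $\varepsilon$-approximations are dense in~$\fA$. If $(P,\lambda)$ is an $\varepsilon$-approximation, then $|\lambda|\leq\|T\|+\varepsilon$. If also $(P',\lambda')$ is an $\varepsilon'$-approximation and $P\wedge P'\neq0$, then $|\lambda-\lambda'|\leq\varepsilon+\varepsilon'$.

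For $m\geq1$, choose a maximal family of $1/m$-approximations $(P,\lambda)$ with pairwise disjoint first entries. By Lemma~\ref{retraction}, the sets $P\cap F$ have dense union in~$F$. Let $g_m\in C(F)$ take the value $\lambda$ on each of them. Then $\|g_m-g_{m'}\|\leq1/m+1/m'$, and we define $\sigma(T)=\lim_mg_m$. We have $\|\sigma(T)\|\leq\|T\|$, and
\begin{equation}\label{symbol}
|\sigma(T)-\lambda|\leq\varepsilon\ \text{ on }P\cap F\quad\text{for every $\varepsilon$-approximation $(P,\lambda)$ of $T$}.
\end{equation}

Let $T,T'\in\BB(C(F))$ and $\varepsilon>0$. For a dense set of $P\in\fA^+$ there are scalars $\lambda$ and $\mu$ such that $(P,\lambda)$ and $(P,\mu)$ are $\varepsilon$-approximations of $T$ and $T'$, respectively. Then $(P,\lambda+\mu)$ is a $2\varepsilon$-approximation of $T+T'$, and $(P,\lambda\mu)$ is a $(\|T'\|+|\lambda|)\varepsilon$-approximation of~$T'T$. Letting $\varepsilon\to0$ in~\eqref{symbol}, we see that $\sigma$ is additive and multiplicative.

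Finally, $(P,\lambda)$ is an $\varepsilon$-approximation of $M_g$ whenever $|g-\lambda|\leq\varepsilon$ on $P\cap F$, and such $P$ are dense by Lemma~\ref{retraction}. Hence $\sigma(M_g)=g$. In particular, $\sigma$ is linear.
\end{proof}

Thus every operator on $C(F)$ is uniquely the sum of a multiplication operator and a member of the closed two-sided ideal $\ker\sigma$. Each point $x\in F$ gives a character $T\mapsto\sigma(T)(x)$ on $\BB(C(F))$, which is consequence~(i) from the Introduction.

In the spaces of \cite{few,plebanek}, the ideal of weakly compact operators plays the role of $\ker\sigma$. So small an ideal is impossible here. The space $C(F)$ contains a complemented copy of $\ell_\infty$, and a projection onto it lies in $\ker\sigma$ because $\BB(\ell_\infty)$ has no characters.

\subsection{Complements and sums of injective spaces}
The next result gives consequences (ii) and~(iii).

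\begin{corollary}
The space $X$ is $2$-injective and has the following properties.
\begin{enumerate}
\item $X\oplus C(F)$ is isomorphic to $C(K)$. Both $C(F)$ and $C(K)$ are $1$-injective, but $X$ is not isomorphic to a $1$-injective space.
\item $X$ contains an isometric copy of the $c_0$-sum of the $1$-injective spaces $C(e_n)$, but no isomorphic copy of their $\ell_\infty$-sum.
\end{enumerate}
\end{corollary}

\begin{proof}
The map $f\mapsto f-f\circ\rho$ is a projection of norm at most $2$ from $C(K)$ onto $X$, and its kernel is isometric to~$C(F)$. Together with~\eqref{iff}, this proves $2$-injectivity and~(1).

The sets $e_n$ are disjoint clopen sets which miss $F$, so $X$ contains the $c_0$-sum. The $\ell_\infty$-sum is isometric to $C(K)$, because $\bigcup_ne_n$ is dense and open in~$K$. It contains $E$, which does not embed in $X=X_{0,1}$ by Lemma~\ref{counting}.
\end{proof}

Rosenthal~\cite{rosenthal} proved that an injective space containing $c_0(\Gamma)$ contains $\ell_\infty(\Gamma)$. Part~(2) shows that this theorem has no vector-valued analogue, even for countable sums of $1$-injective spaces.

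\subsection{Open questions}
Our examples $C(\Omega)$ and $X=C_0(K\setminus F)$ are spaces of continuous functions. They therefore leave open the following weaker form of the classical problem.

\begin{question}
Is every injective Banach space isomorphic to $C(L)$ for some compact Hausdorff space~$L$?
\end{question}

The constant $2$ in Theorem~\ref{main} is optimal for spaces $C(\Omega)$ with the supremum norm. We do not know whether it is optimal for arbitrary Banach spaces.

\begin{question}
Is there a $\lambda$-injective Banach space with $\lambda<2$ which is not isomorphic to a $1$-injective space?
\end{question}

\begin{thebibliography}{99}

\bibitem{amir1} D.~Amir, \emph{Continuous functions' spaces with the bounded extension property}, Bull. Res. Council Israel Sect. F \textbf{10F} (1962), 133--138.

\bibitem{amir2} D.~Amir, \emph{Projections onto continuous function spaces}, Proc. Amer. Math. Soc. \textbf{15} (1964), 396--402.

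\bibitem{accgm} A.~Avil\'es, F.~Cabello S\'anchez, J.~M.~F.~Castillo, M.~Gonz\'alez and Y.~Moreno, \emph{Separably injective Banach spaces}, Lecture Notes in Math. 2132, Springer, 2016.

\bibitem{bj} T.~Bartoszy\'nski and H.~Judah, \emph{Set theory: on the structure of the real line}, A~K~Peters, 1995.

\bibitem{vd} E.~K.~van Douwen, \emph{Applications of maximal topologies}, Topology Appl. \textbf{51} (1993), 125--139.

\bibitem{goodner} D.~B.~Goodner, \emph{Projections in normed linear spaces}, Trans. Amer. Math. Soc. \textbf{69} (1950), 89--108.

\bibitem{hasumi} M.~Hasumi, \emph{The extension property of complex Banach spaces}, T\^ohoku Math. J. (2) \textbf{10} (1958), 135--142.

\bibitem{haydon} R.~Haydon, \emph{On dual $L^1$-spaces and injective bidual Banach spaces}, Israel J. Math. \textbf{31} (1978), 142--152.

\bibitem{hewitt} E.~Hewitt, \emph{A problem of set-theoretic topology}, Duke Math. J. \textbf{10} (1943), 309--333.

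\bibitem{hs} H.~Horowitz and S.~Shelah, \emph{Saccharinity with ccc}, preprint, 2016.

\bibitem{is} J.~R.~Isbell and Z.~Semadeni, \emph{Projection constants and spaces of continuous functions}, Trans. Amer. Math. Soc. \textbf{107} (1963), 38--48.

\bibitem{js} H.~Judah and S.~Shelah, \emph{Forcing minimal degree of constructibility}, J. Symbolic Logic \textbf{56} (1991), 769--782.

\bibitem{kelley} J.~L.~Kelley, \emph{Banach spaces with the extension property}, Trans. Amer. Math. Soc. \textbf{72} (1952), 323--326.

\bibitem{koppelberg} S.~Koppelberg, \emph{Handbook of Boolean algebras, Vol.~1}, North-Holland, 1989.

\bibitem{few} P.~Koszmider, \emph{Banach spaces of continuous functions with few operators}, Math. Ann. \textbf{330} (2004), 151--183.

\bibitem{kl} P.~Koszmider and N.~J.~Laustsen, \emph{A Banach space induced by an almost disjoint family, admitting only few operators and decompositions}, Adv. Math. \textbf{381} (2021), 107613.

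\bibitem{ls} C.~Lambie-Hanson and D.~Schrittesser, \emph{Generalized almost disjoint families and injective Banach spaces}, arXiv:2606.02040.

\bibitem{lindenstrauss} J.~Lindenstrauss, \emph{On complemented subspaces of $m$}, Israel J. Math. \textbf{5} (1967), 153--156.

\bibitem{nachbin} L.~Nachbin, \emph{A theorem of the Hahn--Banach type for linear transformations}, Trans. Amer. Math. Soc. \textbf{68} (1950), 28--46.

\bibitem{plebanek} G.~Plebanek, \emph{A construction of a Banach space $C(K)$ with few operators}, Topology Appl. \textbf{143} (2004), 217--239.

\bibitem{ps} G.~Plebanek and A.~Salguero-Alarc\'on, \emph{The complemented subspace problem for $C(K)$-spaces: a counterexample}, Adv. Math. \textbf{426} (2023), 109103.

\bibitem{rosenthal} H.~P.~Rosenthal, \emph{On relatively disjoint families of measures, with some applications to Banach space theory}, Studia Math. \textbf{37} (1970), 13--36.

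\bibitem{shelah} S.~Shelah, \emph{Constructions of many complicated uncountable structures and Boolean algebras}, Israel J. Math. \textbf{45} (1983), 100--146.

\bibitem{wolfe} J.~Wolfe, \emph{Injective Banach spaces of continuous functions}, Trans. Amer. Math. Soc. \textbf{235} (1978), 115--139.

\bibitem{zippin} M.~Zippin, \emph{Extension of bounded linear operators}, Handbook of the geometry of Banach spaces, Vol.~2, North-Holland, 2003, 1703--1741.

\end{thebibliography}

\end{document}
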